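\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\diag}{\operatorname{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\Prob}{\mathbb P}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bp}{\bar\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\cG}{\mathcal G}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\begin{document}

\title{Bulk and Edge Universality of Eigenvalues and Eigenvector Nonorthogonality in Complex Symmetric Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Complex symmetric random matrices represent class AI$^\dagger$, one of the three conjectured universality classes of dissipative quantum chaos. Akemann, Fyodorov and Savin found the joint law of one eigenvalue and its eigenvector for Gaussian entries, and conjectured that its large-$N$ limits are universal. We prove this conjecture for independent entries with the Gaussian mean and covariance, and extend it to any number of eigenvalues. With $4+\kappa$ bounded moments, the local process of eigenvalues, marked by their nonorthogonality overlaps, converges to one universal limit in the bulk and to another at the edge. If all moments are bounded, as for Bernoulli entries, all correlation functions converge as well. The limits are explicit matrix integrals, obtained from an exact finite-$N$ formula for $k$ eigenvalues and their overlaps.
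\end{abstract}
\maketitle

Open quantum systems and wave systems with loss or gain are described by non-Hermitian operators \cite{AGU}. When the dynamics is chaotic, their spectra are expected to look locally like those of random matrices \cite{GHS}. Only three kinds of generic local statistics are believed to occur, in the bulk \cite{HKKU} and at the edge \cite{AAKP}. They are represented by complex Ginibre (class A), complex symmetric (class AI$^\dagger$) and complex self-dual (class AII$^\dagger$) matrices. The most basic part of this belief is that local statistics do not depend on the distribution of the entries. In class A this is a theorem. It was proved under four matching moments by Tao and Vu \cite{TV}, at the edge by Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES}, and in the bulk by Maltsev and Osman \cite{MO}. Osman extended it to $4+\kappa$ moments \cite{Osparse} and to the overlap of one eigenvector \cite{Ooverlap}.

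For class AI$^\dagger$, analytic progress has concerned Gaussian matrices. Using the Kac--Rice method of Ref.~\cite{Fyo}, Akemann, Fyodorov and Savin \cite{AFS} computed the joint density of one eigenvalue and its eigenvector. They found edge laws different from the Ginibre ones and, supported by simulations with Bernoulli entries, conjectured that these laws are universal. Crumpton and Mezzadri \cite{CM} studied the density in the crossover to class A. Xiao, Chen and Ryu \cite{XCR} expressed the joint density of all $N$ eigenvalues as a noncompact orbital integral, leaving its large-$N$ limits open. Bulk two-point functions of eigenvalues and overlaps have been derived by the replica method \cite{CXLR,CXR}. To our knowledge, neither the existence of the limiting point processes nor any local universality statement has been proved in this class. This Letter proves both.

We treat eigenvalues and eigenvectors together. If $J=J^T$ and $Jv_i=z_iv_i$ with $v_i^\dagger v_i=1$, then $v_i^T$ is a left eigenvector. The diagonal overlap of Chalker and Mehlig \cite{ChM} is therefore $\mathcal O_{ii}=|v_i^Tv_i|^{-2}$. We set $\mathcal O_{ii}=\infty$ at a multiple eigenvalue. Below, a bar denotes complex conjugation, $\|\cdot\|$ is the Frobenius norm, and $\av{\cdots}$ is an average.

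\textit{Main results}.---Let $J=(x_{ij}/\sqrt N)$ be a symmetric $N\times N$ matrix. The complex variables $x_{ij}$, $i\le j$, are independent, and their laws may depend on $i,j,N$. Assume that, for some $\kappa>0$,
\begin{equation}\label{ens}
\av{x_{ij}}=0,\qquad \sup_{i,j,N}\av{|x_{ij}|^{4+\kappa}}<\infty,\qquad\text{and}\qquad \av{|x_{ij}|^2}=1,\quad \av{x_{ij}^2}=0\quad(i<j).
\end{equation}
No density and no condition on the third moments is required. The Gaussian ensemble is $J=G/\sqrt N$, where $G=G^T$ has density proportional to $e^{-\|G\|^2/2}$. The spectrum fills the unit disk; the matrix of Ref.~\cite{AFS} is $\sqrt2J$.

Fix a point $re^{i\theta}$ with $0\le r\le1$, and define a point process on $\mathbb C\times[0,\infty]$ by
\begin{equation}\label{proc}
\Pi_N=\sum_{i=1}^N\delta_{(\zeta_i,\sigma_i)},\qquad \zeta_i=\sqrt N(e^{-i\theta}z_i-r),\qquad \sigma_i=\frac{\mathcal O_{ii}}m,\qquad
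m=\begin{cases}N(1-r^2),&r<1,\\ \sqrt N,&r=1.\end{cases}
\end{equation}

\begin{theorem}\label{univ}
There are point processes $\Pi_{\rm bulk}$ and $\Pi_{\rm edge}$, determined by the correlation measures (\ref{bulk}) and (\ref{edge}) below, with the following properties for every ensemble (\ref{ens}).

(a) $\Pi_N$ converges in law, in the vague topology, to $\Pi_{\rm bulk}$ if $r<1$ and to $\Pi_{\rm edge}$ if $r=1$.

(b) If $\sup_{i,j,N}\av{|x_{ij}|^p}<\infty$ for every $p$, then for every $k$ the $k$-point correlation measure of $\Pi_N$ converges to that of the limit, against continuous test functions of compact support in $(\mathbb C\times[0,\infty])^k$.
\end{theorem}

\textit{Spectral and nonorthogonality correlations}.---The limits come from an exact Gaussian formula. Choose a set $I$ of $k$ eigenvalues $\lambda_1,\dots,\lambda_k$ of $G$. Let the columns of $Q$ be an orthonormal basis of the span of their eigenvectors, and put
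\[
S_I=Q^TQ,\qquad T_I=Q^\dagger GQ .
\]
These $k\times k$ matrices are defined up to $(S,T)\mapsto(u^TSu,u^\dagger Tu)$ with $u$ unitary. They determine the chosen eigenvalues and all overlaps between their eigenvectors. In particular, if $Tt_j=\lambda_jt_j$ and $\|t_j\|=1$, then $\mathcal O_{jj}=|t_j^TSt_j|^{-2}$.

Let $q$ be a $2k\times2k$ matrix made of $k^2$ blocks $\left(\begin{smallmatrix}\alpha&\beta\\-\bar\beta&\bar\alpha\end{smallmatrix}\right)$, and let $dq=\prod d^2\alpha\,d^2\beta$. In $\av{\cdots}_q$ all $\alpha,\beta$ are independent standard complex Gaussians. For symmetric matrices $A_1,\dots,A_k$ of a common size, define the Pfaffian polynomial $P$ by
\begin{equation}\label{P}
P(q;A)^2=\det\begin{pmatrix}\mathbf A&iq\otimes1\\ iq^\dagger\otimes1&\bar{\mathbf A}\end{pmatrix},\qquad \mathbf A=\bigoplus_{j=1}^k1_2\otimes A_j,\qquad P(0;A)=\prod_j|\det A_j|^2 .
\end{equation}
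We write $P(q;\boldsymbol\lambda)$ when the $A_j$ are the scalars $\lambda_j$.

\begin{theorem}\label{exact}
Let $N>2k$. Let $S$ be the $k\times k$ corner of $U^TU$, with $U$ Haar distributed in $U(N)$, and let $B$ be an independent $k\times k$ version of $G$. Put $T=S^{-1}B$, denote its eigenvalues by $\lambda_j$, and set
\[
R=(1-S^\dagger S)^{1/2},\qquad a_j=R(T-\lambda_j)S^{-1}R^T-\lambda_j\bar S,\qquad c_{N,k}=\prod_{j=1}^k\frac{(j-1)!}{(N-j)!}.
\]
Then for every measurable $\Phi\ge0$ invariant under the above unitary action,
\begin{equation}\label{KR}
\Big\langle\sum_{|I|=k}\Phi(S_I,T_I)\Big\rangle=c_{N,k}\av{\Phi(S,T)\,e^{-\|RT\|^2}\av{P(q;a)P(q;\boldsymbol\lambda)^{N-2k}}_q}_{S,B}.
\end{equation}
\end{theorem}

For $k=1$, with $x=|\lambda|^2$ and $y=1/\mathcal O$, this gives the intensity
\[
\frac{y(1-y)^{(N-3)/2}e^{-x+xy/2}}{4\pi\Gamma(N-1)}\int_0^\infty\rho e^{-\rho}(\rho+xy)(\rho+x)^{N-2}d\rho
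\]
with respect to $d^2\lambda\,dy$. This is an integral form of the main formula of Ref.~\cite{AFS}.

\textit{Universal large-$N$ results}.---Now let $S,B$ range over all complex symmetric $k\times k$ matrices, with Lebesgue measure on their entries $i\le j$. Let $T=S^{-1}B$ have eigenvalues $w_j$ and unit eigenvectors $t_j$. Put $W=\bigoplus_jw_j1_2$ and $b_j=(T-w_j)S^{-1}$. The intensity of unordered $k$-tuples of the limiting process is the image, under $(S,B)\mapsto\{(w_j,|t_j^TSt_j|^{-2})\}_{j\le k}$, of
\begin{align}
d\mu_k^{\rm bulk}&=C_k^{\rm bulk}\,dS\,dB\;e^{-\|T\|^2-\frac12\|S\|^2}\int_{Sp(k)}P(q;b)\,e^{\frac12\Tr Wq\bar Wq^\dagger}\,d_Hq,\label{bulk}\\
d\mu_k^{\rm edge}&=C_k^{\rm edge}\,dS\,dB\;e^{-\|T\|^2-\frac14\|S^\dagger S\|^2+\Re\Tr S^\dagger ST}\nonumber\\
&\qquad\times\int P(q;b-\bar S)\,e^{-\frac14\Tr[(qq^\dagger)^2+2qq^\dagger W+2q^\dagger q\bar W+W^2+\bar W^2]}\,dq.\label{edge}
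\end{align}
Here $Sp(k)$ is the group of unitary $q$, with Haar probability measure $d_Hq$. With $n_k=(2\pi)^{-k}\pi^{-k(k-1)/2}$, the constants are
\begin{equation}\label{const}
C_k^{\rm bulk}=n_k^2\prod_{j=1}^k\frac{(j-1)!}{(2j-1)!},\qquad C_k^{\rm edge}=\frac{n_k^2}{(2\pi)^{k/2}\pi^{2k^2}}\prod_{j=1}^k(j-1)!.
\end{equation}

For $k=1$ the bulk intensity with respect to $d^2\zeta\,d\sigma$ is $e^{-1/(2\sigma)}/(4\pi\sigma^3)$. At the edge, with $s=2\Re\zeta$, it is
\begin{equation}\label{edge1}
\frac{e^{-\frac1{4\sigma^2}+\frac s{2\sigma}}}{8\pi\sigma^3}\left[\sqrt{\frac2\pi}\Big(\frac1\sigma-s\Big)e^{-s^2/2}+\Big(1-\frac s\sigma+s^2\Big)\operatorname{erfc}\frac s{\sqrt2}\right].
\end{equation}
These are the laws found in Ref.~\cite{AFS}, and the integral of (\ref{edge1}) over $\sigma$ is their edge profile divided by $\pi$. Theorem~\ref{univ}(b) applies to the Bernoulli matrices simulated there, for which $x_{ij}=(\pm1\pm i)/\sqrt2$.

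\textit{Discussion}.---The proof of universality replaces the entries of $J$ by Gaussian ones, one at a time, as in Refs.~\cite{TV,EYY}. In the bulk this method normally needs four nearly matching moments. Here two suffice, for the following reason. Near a point $z$, local observables of $M=J-z$ hardly change under a congruence $M\mapsto g^TMg$ that acts on finitely many coordinates. Integration by parts turns this invariance into linear relations, or loop equations, among the averaged derivatives of the observable. These relations force the fourth-order terms in the replacement to be small. The only resolvent estimate needed for non-Gaussian matrices is an upper bound on individual entries, so one argument covers the bulk and the edge.

Loop equations were recently used by Bourgade and Huang \cite{BH} to characterize Hermitian local statistics and prove their universality. Related cancellations appear in edge comparisons \cite{LS}. We do not use a characterization of the limit. The argument is given in the Supplemental Material (SM), and the Gaussian asymptotics in the End Matter.

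We do not treat elliptic ensembles, where $\langle x_{ij}^2\rangle\ne0$, or class AII$^\dagger$. Off-diagonal overlaps are covered only for Gaussian entries. We have also not reduced (\ref{bulk}) at $k=2$ to the closed form predicted in Ref.~\cite{CXLR}.

\section*{End Matter}
\setcounter{equation}{0}\renewcommand{\theequation}{A\arabic{equation}}
\subsection*{Appendix: Large $N$ asymptotics}

We show that the rescaled measure (\ref{KR}) converges to (\ref{bulk}) or (\ref{edge}) in total variation on $\{\max_j|w_j|\le K\}$, for fixed $k,r,K$. Here and in the SM, $c,C>0$ are independent of $N$, and $\poly$ is a quantity bounded by an $N$-independent polynomial in the norms of its arguments. Note that $c\sqrt N\le m\le N$.

Put $\lambda=\sqrt Nr$ and $x=\lambda^2$. Replace $T$ in (\ref{KR}) by $\lambda+T$, so that $\lambda_j=\lambda+w_j$, and let $e_w=\exp(2\lambda\sum_j\Re w_j)$.

\textit{The weight}.---The corner $S$ has density $d_N\det(1-S^\dagger S)^{(N-2k-1)/2}$ on symmetric contractions \cite{FM}. Rescaling $S$ by $\sqrt N$ gives $d_N\sim n_kN^{k(k+1)/2}$. The density of $B=S(\lambda+T)$ is $n_ke^{-\|B\|^2/2}$. Apart from $d_Nn_k$, the total weight is therefore the left side of
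\begin{equation}\label{weight}
\det(1-S^\dagger S)^{\frac{N-2k-1}2}e^{-\|\lambda+T\|^2+\frac12\|S(\lambda+T)\|^2}\le Ce^{-kx}e_w^{-1}e^{-cm\|S\|^2-c\|T\|^2}.
\end{equation}
This bound holds for every $T$ with eigenvalues $|w_j|\le K$, whether or not $ST$ is symmetric.

To prove it, put $\alpha=\sqrt N\|S^\dagger S\|$ and $\beta=\|T\|$. Since $\Tr T^2$ is bounded, $\|T+T^\dagger\|/2\le\beta/\sqrt2+C$. Use $\log(1-t)\le-t-t^2/2-t^3/3$. After removing $e^{-kx}e_w^{-1}$, the logarithm of the left side is at most
\[
C-\tfrac12(N-x)\|S\|^2-\tfrac14\alpha^2-\tfrac16N\|S\|_\op^6+\alpha(\beta/\sqrt2+C)-(1-\tfrac12\|S\|_\op^2)\beta^2 .
\]
If $\|S\|_\op^2\le1/2$, the quadratic form in $(\alpha,\beta)$ is uniformly negative definite. Otherwise $N\|S\|_\op^6\ge c\alpha^2$, and it is again uniformly negative definite. Finally, $\alpha^2\ge c\sqrt N\|S\|^2-C$. This proves (\ref{weight}).

\textit{The $q$-average}.---Fix an integer $n$. Put $\Gamma=x+qq^\dagger=N+\sqrt N\,\Xi$ and $x+q^\dagger q=N+\sqrt N\,\Xi'$. At $W=0$ we have $P(q;\boldsymbol\lambda)=\det\Gamma^{1/2}$. In the singular value decomposition of $q$, the two unitary factors are independent and Haar distributed in $Sp(k)$. The doubly degenerate eigenvalues $\rho_j$ of $qq^\dagger$ have density proportional to $\prod_j\rho_je^{-\rho_j}\prod_{i<j}(\rho_i-\rho_j)^4$. Laplace's method at $x+\rho_j=N$ gives
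\[
Z_n:=\av{\det\Gamma^{(N-n)/2}}_q\sim\gamma_k\,e^{kx}(e^{-N}N^{N-n})^km^kN^{k^2-k/2}.
\]
In the bulk, $\gamma_k=(2\pi)^{k/2}/\prod_{j\le k}(2j-1)!$ is the ratio of the Gaussian and Laguerre Selberg integrals \cite{Log}. At the edge, $\gamma_k=\pi^{-2k^2}\int e^{-\Tr(qq^\dagger)^2/4}dq$. By Stirling's formula,
\begin{equation}\label{norm}
c_{N,k}d_Ne^{-kx}Z_n\sim \frac{n_k\gamma_k}{(2\pi)^{k/2}}\Big(\prod_{j\le k}(j-1)!\Big)m^kN^{k(2k-n)}.
\end{equation}

Tilt the law of $q$ by $\det\Gamma^{(N-n)/2}$ and put $\hat q=q/\sqrt m$. The same expansion gives the following limits. In the bulk, $\hat q$ is Haar distributed, $\Xi$ is an independent quaternion Hermitian matrix with density $\propto e^{-\Tr\Xi^2/4}$, and $\Xi'=\hat q^\dagger\Xi\hat q$. At the edge, $\Xi=\hat q\hat q^\dagger$, $\Xi'=\hat q^\dagger\hat q$, and $\hat q$ has density $\propto e^{-\Tr\Xi^2/4}$.

For $\|\Xi\|_\op\le\sqrt N/2$, expanding the logarithm of the determinant (\ref{P}) to second order in $W$ gives
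\begin{equation}\label{expand}
\Big(\frac{P(q;\boldsymbol\lambda)}{\det\Gamma^{1/2}}\Big)^{N-n}=e_w\exp\Big\{-\frac r2\Tr(\Xi W+\Xi'\bar W)-\frac{r^2}4\Tr(W^2+\bar W^2)+\frac m{2N}\Tr W\hat q\bar W\hat q^\dagger+O\Big(\frac{1+\|\Xi\|^2}{\sqrt N}\Big)\Big\}.
\end{equation}
The modulus is at most $Ce_we^{C\|\Xi\|}$, and on this region $\Xi$ has uniform Gaussian tails under the tilted law. Outside it, use $|P(q;\boldsymbol\lambda)|\le\prod_j(\sqrt{x+\rho_j}+K)^2$, which follows from the singular values of the matrix in (\ref{P}) at $W=0$. The outer region then contributes at most $e^{-cN}Z_n$. Hence limits may be taken under the $q$-average, and for every fixed $p$
\begin{equation}\label{qbound}
\av{(1+\|\hat q\|)^p|P(q;\boldsymbol\lambda)|^{N-n}}_q\le Ce_wZ_n .
\end{equation}
In the bulk, the Gaussian average over $\Xi$ produces $\exp[\frac{r^2}4\Tr(W+\hat q\bar W\hat q^\dagger)^2]$. Since $m/N=1-r^2$, the exponent in (\ref{expand}) becomes $\frac12\Tr W\hat q\bar W\hat q^\dagger$, which does not depend on $r$.

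\textit{Passage to the limit}.---Take $n=2k$ and use the variables $\hat S=\sqrt mS$ and $\hat B=\hat ST$. The Jacobian is $m^{-k(k+1)}$, and $P(q;a)=m^{k^2}P(\hat q;\hat a)$ with
\[
\hat a_j=R(T-w_j)\hat S^{-1}R^T-(\lambda_j/m)\bar{\hat S}.
\]
These powers of $m$ cancel the one in (\ref{norm}). Also $R\to1$, and $\lambda_j/m$ tends to $0$ in the bulk and to $1$ at the edge. Expanding the left side of (\ref{weight}) now gives (\ref{bulk})--(\ref{const}) pointwise.

It remains to dominate the integrand. By the Grassmann representation in the SM, each term of $P(\hat q;\hat a)$ contains one minor of each $\hat a_j$ and one of its conjugate. Every such minor is at most $\poly(\hat S,T)/|\det\hat S|$. By (\ref{weight}) and (\ref{qbound}), a majorant is $C|\det\hat S|^{-2k}e^{-c\|\hat S\|^2-c\|T\|^2}$. If $s_i$ are the singular values of $\hat S$, then
\[
\int e^{-c\|\hat S^{-1}\hat B\|^2}d\hat B=\frac{C|\det\hat S|^{2k}}{\prod_{i<j}(s_i^2+s_j^2)}.
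\]
The radial part of $d\hat S$ is proportional to $\prod_{i<j}|s_i^2-s_j^2|\prod_is_i\,ds_i$. The majorant is therefore integrable, and dominated convergence completes the proof.

\clearpage
\setcounter{secnumdepth}{2}\setcounter{section}{0}\setcounter{equation}{0}
\renewcommand{\theequation}{S\arabic{equation}}\renewcommand{\thesection}{S-\Roman{section}}
\begin{center}\textbf{\large Supplemental Material}\end{center}

Section~\ref{S1} proves Theorem~\ref{exact}. Section~\ref{S2} bounds Gaussian resolvents and constructs the limiting processes. Section~\ref{S3} compares different ensembles, and Sec.~\ref{S4} deduces Theorem~\ref{univ}. Multiplying $J$ by a phase preserves (\ref{ens}), so we take $\theta=0$. We keep the notation $\lambda=\sqrt Nr$. An event has \emph{overwhelming probability} if its complement has probability $O(N^{-p})$ for every $p$.

\section{Invariant subspaces and integral representation}\label{S1}

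\subsection{Ensemble averages}

For deterministic symmetric matrices $A_j$,
\begin{equation}\label{dual}
\Big\langle\prod_{j=1}^k|\det(G-A_j)|^2\Big\rangle=\av{P(q;A)}_q .
\end{equation}
Dualities of this type are known \cite{LZ,AAKP,For,KKR}. We include the proof in the form needed here.

Represent $\det(A_j-G)$ by the Berezin integral of $\exp[\psi_{j1}^T(A_j-G)\psi_{j2}]$, and its conjugate in the same way with fields $\chi_{j1},\chi_{j2}$. Since $\av{G_{ab}\bar G_{cd}}=\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc}$, averaging over $G$ gives
\[
\exp\Big[-\sum_{j,l}\big\{(\psi_{j1}^T\chi_{l1})(\psi_{j2}^T\chi_{l2})-(\psi_{j1}^T\chi_{l2})(\psi_{j2}^T\chi_{l1})\big\}\Big]=\Big\langle\exp\Big[i\sum q_{j\mu,l\nu}\,\psi_{j\mu}^T\chi_{l\nu}\Big]\Big\rangle_q .
\]
Let $\epsilon=\bigoplus_j\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. At fixed $q$, the Berezin integral is the Pfaffian of $\left(\begin{smallmatrix}\epsilon\mathbf A&iq\\-iq^T&\epsilon\bar{\mathbf A}\end{smallmatrix}\right)$, normalized as in (\ref{P}) at $q=0$. Multiply both block rows by $\epsilon^{-1}$ and substitute $q\to\epsilon q$, which preserves the law of $q$. Since $\bar q=\epsilon q\epsilon^{-1}$, this gives (\ref{P}) and (\ref{dual}).

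If $G$ occupies only some of the coordinates, the same proof replaces $1$ in $q\otimes1$ by the projector onto them. The polynomial $P$ factorizes over common diagonal blocks of the $A_j$. For $k=1$,
\begin{equation}\label{dual1}
\av{|\det(G-A)|^2}=\int_0^\infty\rho e^{-\rho}\det(\rho+A^\dagger A)\,d\rho .
\end{equation}

\subsection{Counting invariant subspaces}

For a generic $N\times k$ isometry $Q$, there is a unitary completion $U=(Q,Q_\perp)$ with
\begin{equation}\label{basis}
\Omega:=U^TU=\begin{pmatrix}S&\tilde R^T\\ \tilde R&\Omega'\end{pmatrix},\qquad \tilde R=\begin{pmatrix}R\\0\end{pmatrix},\qquad\Omega'=(-\bar S)\oplus1_{N-2k},\qquad U^TGU=\begin{pmatrix}B&Y^T\\Y&G'\end{pmatrix}.
\end{equation}
Indeed, a change of $Q_\perp$ brings $\tilde R$ to this form, and unitarity of $\Omega$ then forces the block $-\bar S$. The remaining symmetric unitary block is unitarily congruent to the identity. The matrix $U^TGU$ has the law of $G$. Thus $B,Y,G'$ are independent, and $Y$ has standard complex Gaussian entries.

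Almost surely $G$ has simple spectrum. Its invariant $k$-planes then correspond to the sets $I$, and have $\det S\neq0$. They are the zeros of the section $Q_\perp^\dagger GQ=\bar{\tilde R}B+\bar\Omega'Y$ over the Grassmannian, whose volume is $\pi^{k(N-k)}c_{N,k}$. By the Kac--Rice formula \cite{AW}, their intensity is the density of the section at zero times the conditional mean of its Jacobian.

The section vanishes exactly when $B=ST$ and $Y=\tilde RT$ for some $T$. Since $|\det\Omega'|=|\det S|$, its density at zero, given $B$, is
\begin{equation}\label{dens0}
\pi^{-k(N-k)}|\det S|^{-2k}e^{-\|RT\|^2}.
\end{equation}
Its derivative at a zero is $X\mapsto Q_\perp^\dagger GQ_\perp X-XT$, with real Jacobian $\prod_j|\det(Q_\perp^\dagger GQ_\perp-\lambda_j)|^2$.

To compute this, note that $\det(G-z)=\det(T-z)\det(Q_\perp^\dagger GQ_\perp-z)$. The first block column of $U^T(G-z)U$ has the right factor $T-z$. Remove it, take the Schur complement of $S$, and use $S^{-1}T^T=TS^{-1}$. This gives
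\[
|\det(Q_\perp^\dagger GQ_\perp-\lambda_j)|=|\det S|\,\big|\det(G'-a_j\oplus\lambda_j1_{N-2k})\big| .
\]
The powers of $|\det S|$ cancel those in (\ref{dens0}). Averaging over $G'$ by (\ref{dual}) proves Theorem~\ref{exact}.

\section{Resolvents of the Gaussian ensemble}\label{S2}

Both lemmas of this section use the following observation. Let $g$ be an independent standard complex Gaussian vector. Given $G$, the vector $\phi=(G-z)^{-1}g$ has density
\begin{equation}\label{phi}
\pi^{-N}|\det(G-z)|^2e^{-\|(G-z)\phi\|^2}.
\end{equation}
By the Paley--Zygmund inequality, $\|\phi\|^2\ge\frac12\|(G-z)^{-1}\|^2$ with conditional probability at least $1/8$.

\subsection{One spectral point}

\begin{lemma}\label{one}
Let $|z-\lambda|\le K$ and $f(w)=e^{-\lambda w}\det(G-z-w)/\det(G-z)$. For $L\ge1$,
\[
\Prob\big(\|(G-z)^{-1}\|^2>Lm\big)\le C/L,\qquad \Prob\Big(\sup_{|w|\le K}|f(w)|>L\Big)\le C/L .
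\]
\end{lemma}

\textit{Proof}.---Put $s=\|\phi\|^2$, $\tau=(1+s)^{-1}$ and $t=m\tau$. We claim that for bounded $w$
\begin{equation}\label{sdens}
\av{|f(w)|^2;\ s\in ds}\le C\tau e^{-ct}(t+|w|^2)\,ds .
\end{equation}
At $w=0$ this gives $\Prob(s>Lm)\le C/L$, and hence the first bound. It also gives $\av{|f(w)|^2;\,s\le Lm}\le CL$. The submean inequality for $|f|^2$ and Markov's inequality then give the second bound.

To prove (\ref{sdens}), write $\phi=\sqrt s\,v$ and use (\ref{basis}) with $Q=v$, choosing the phase so that $S=\sqrt y\ge0$. For uniform $v$, the density of $y$ is $\frac{N-1}2(1-y)^{(N-3)/2}$. In this proof let $x=|z|^2$, $x'=|z+w|^2$ and $\tau_2=(1+2s)^{-1}$.

The determinant in (\ref{phi}) cancels the denominator of $|f|^2$. The exponential tilts the Gaussian law of the first column of $U^T(G-z)U$. Its mean becomes $-z(S\tau_2,R\tau,0,\dots)$, and its variances become $(2\tau_2,\tau,\tau,\dots)$. The normalization of this tilt, times the radial volume element $s^{N-1}/\Gamma(N)$, equals
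\[
\frac{\tau_2(1-\tau)^{N-1}}{\Gamma(N)}e^{-x+x\tau+xys^2\tau\tau_2}\le\frac{C\tau e^{-ct}}{\Gamma(N)}e^{-x+xy/2}.
\]
We used $s^2\tau\tau_2\le1/2$ and the bound $(1-u)^{N-3}e^{xu}\le Ce^{-cmu}$ on $[0,1]$, which follows from $\log(1-u)\le-u-u^2/2$.

Multiply the first row and column by $\tau^{-1/2}$. The tilted matrix $U^T(G-z-w)U$ then has the law of $G-a\oplus(z+w)1_{N-2}$, plus an independent centered Gaussian in position $(1,1)$. That Gaussian has variance $2\tau_2/\tau^2-2\in[0,2/\tau]$, and
\[
a=\begin{pmatrix}S(z\tau_2+w)/\tau&R(z\tau+w)/\sqrt\tau\\R(z\tau+w)/\sqrt\tau&-S(z+w)\end{pmatrix}.
\]
By (\ref{dual1}), the tilted mean of $|\det(G-z-w)|^2$ is at most
\[
\int_0^\infty\rho e^{-\rho}(\rho+x')^{N-2}\big\{\tau^2\det(\rho+a^\dagger a)+2\tau(\rho+x'y)\big\}\,d\rho .
\]
Since $N\le Cm^2$, the entries $a_{11},a_{12},a_{22}$ are bounded by $C\sqrt m$ times $\sqrt{my}(1+|w|/t)$, $\sqrt t+|w|/\sqrt t$ and $\sqrt{my}$, respectively. The expression in braces is therefore at most $C(1+\rho/m)^2(1+my)^2(t+t^4+|w|^2)$.

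The $y$-average of $e^{xy/2}(1+my)^2$ is at most $CN/m$. If $\gamma$ has the Gamma distribution with parameter $N-1$, then
\[
\frac{e^{-x}}{\Gamma(N)}\int_0^\infty\rho e^{-\rho}(\rho+x')^{N-2}\Big(1+\frac\rho m\Big)^2d\rho=\frac{e^{x'-x}}{N-1}\av{(\gamma-x')_+\Big(1+\frac{(\gamma-x')_+}m\Big)^2}\le\frac{Cm}Ne^{x'-x}.
\]
As $x'-x=2\lambda\Re w+O(1)$, these bounds prove (\ref{sdens}). \hfill$\square$

By Jensen's formula and Lemma~\ref{one}, the number of points $\zeta_i$ in a fixed disk has an exponential tail, uniformly in $N$. The End Matter shows that all correlation measures converge. The method of moments therefore proves Theorem~\ref{univ} for Gaussian entries and constructs $\Pi_{\rm bulk}$ and $\Pi_{\rm edge}$. Since $\mu_2$ is absolutely continuous, their points have distinct positions almost surely.

\subsection{Several spectral points}

The next lemma is needed only for Theorem~\ref{univ}(b). It takes the place of a least singular value estimate for discrete entries.

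\begin{lemma}\label{many}
Fix $k,K$ and $\ep>0$. Let $\lambda_j=\lambda+w_j$, with $|w_j|\le K$ and $|w_i-w_j|\ge1/K$ for $i\ne j$. Then
\[
\Prob\big(\|(G-\lambda_j)^{-1}\|^2\ge N^{1+\ep}\text{ for all }j\le k\big)\le CN^{-\ep k}.
\]
\end{lemma}

\textit{Proof}.---Put $\phi_j=(G-\lambda_j)^{-1}g_j$ with independent $g_j$, and $s_j=\|\phi_j\|^2$. It suffices to bound the probability that all $s_j\ge N^{1+\ep}/2$. Write $(\phi_1,\dots,\phi_k)=Q\Lambda$ with $Q$ an isometry, and put $T=\Lambda\diag(w_j)\Lambda^{-1}$. The columns $t_j$ of $V=\Lambda\diag(s_j^{-1/2})$ are unit eigenvectors of $T$.

Let $T_l,V_l,\Lambda_l$ refer to the first $l$ vectors, and choose $\Lambda$ upper triangular. Solving for the last eigenvector of $T_l$ gives
\[
\|V_l^{-1}\|\le C\|V_{l-1}^{-1}\|^2(1+\|T_l\|).
\]
In particular, $\|V^{-1}\|\le\poly(T)$. Let $l$ be the first index with $\|T_l\|>\log N$, or $l=k$ if there is none. Then $\sqrt N\|\Lambda_l^{-1}\|\le N^{-\ep/3}(1+\|T_l\|)$. The identity $GQ=Q(\lambda+T)+(g_1,\dots,g_k)\Lambda^{-1}$, applied to $l$ vectors, now gives $\|T_l\|\le C\sqrt N$ outside an event of probability $Ce^{-cN}$. It is therefore enough to show, for every $k$ and $b\in\{0,\log N\}$, that the event
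\begin{equation}\label{event}
\min_js_j\ge\tfrac12N^{1+\ep},\qquad b\le\|T\|\le C\sqrt N,\qquad\sqrt N\|\Lambda^{-1}\|\le N^{-\ep/3}(1+\|T\|)
\end{equation}
has probability at most $CN^{-\ep k}e^{-cb^2}$.

We integrate the product of the densities (\ref{phi}). The volume element is $\pi^{k(N-k)}c_{N,k}|\det\Lambda|^{2(N-k)}d\Lambda\,dQ$, where $dQ$ is the Haar probability measure and $\Lambda$ now ranges over all $k\times k$ matrices. In the basis (\ref{basis}), put
\[
E=\begin{pmatrix}E_0\\E_1\end{pmatrix}=\begin{pmatrix}B-S(\lambda+T)\\Y-\tilde R(\lambda+T)\end{pmatrix},\qquad\tilde g=E\Lambda .
\]
The exponentials in (\ref{phi}) multiply to $e^{-\|\tilde g\|^2}$. Let $g'$ denote the first $2k$ rows of $\tilde g$.

Set $S'=V^TSV$ and $B'=V^T(B-\lambda S)V$. Then $V^TE_0V=B'-S'\diag(w_j)$. Since the $w_j$ are separated, $(S,B)\mapsto(\diag S',E_0)$ is a linear bijection, with inverse Jacobian $\poly(T)$. Hence
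\[
dS\,dB\,dY=\poly(T)\,|\det\Lambda|^{-2N}d(\diag S')\,d\tilde g .
\]
On (\ref{event}) we have
\[
\tfrac12\|B\|^2+\|Y\|^2\ge\|\lambda+T\|^2-\tfrac12\|S(\lambda+T)\|^2-CN^{-\ep/3}(1+\|T\|)\|g'\|,
\]
so (\ref{weight}) bounds the density of $(S,B,Y)$, up to a factor $e^{o(1)(1+\|T\|^2+\|g'\|^2)}$.

It remains to average $\prod_j|\det(G-\lambda_j)|^2$ over $G'$. A real rotation of the last $N-2k$ coordinates confines $E$ to its first $4k$ rows. By (\ref{dual}), the average is $\langle\tilde P\,P(q;\boldsymbol\lambda)^{N-4k}\rangle_q$. Here $\tilde P$ is the Pfaffian for the first $4k$ coordinates, with $q$ absent from the first $k$.

Scale these coordinates, in groups of sizes $k,k,2k$, by $m^{1/4},m^{-1/4},N^{-1/4}$. This multiplies $\tilde P$ by $N^{-2k^2}$. All matrix entries are then bounded by $\poly(\sqrt mS,T,\hat q,g',\tilde g/\sqrt N)$. Moreover, $U^T(G-\lambda_j)U$ maps $(t_j,0)$ to $Et_j=\tilde g_j/\sqrt{s_j}$, where $\tilde g_j$ is the $j$th column of $\tilde g$. For each $j$, the scaled matrix in (\ref{P}) thus maps four orthonormal vectors to vectors of norm $\poly\cdot\sqrt{N/s_j}$. Hadamard's inequality gives $|\tilde P|\le N^{2k^2}\poly\cdot\prod_j(N/s_j)$.

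Apply (\ref{qbound}) and (\ref{norm}) with $n=4k$. All prefactors combine to $O(m^k)$. Since $|S'_{jj}|\le\|S\|$, the integral over $\diag S'$ contributes $O(m^{-k})$. The normalized Gaussian integral over $\tilde g$ is bounded. Finally, $|\det\Lambda|^{-2k}d\Lambda=C|\det V|^{-2k}dV\prod_jds_j/s_j$, where $dV$ is the uniform measure on unit columns. The probability of (\ref{event}) is therefore at most
\[
C\sup_{\|T\|\ge b}\big[\poly(T)e^{-c\|T\|^2}\big]\prod_{j=1}^k\int_{N^{1+\ep}/2}^\infty\frac{N\,ds_j}{s_j^2},
\]
as required. \hfill$\square$

\section{Comparison with two matching moments}\label{S3}

\subsection{Truncation and a resolvent bound}

Fix $0<\delta\le1/8$ with $(4+\kappa)(\frac12-2\delta)>2$, and a large constant $C_0$. Call a symmetric matrix $J$ \emph{admissible} if its entries $J_{ij}$, $i\le j$, are independent and centered, and
\[
|J_{ij}|\le N^{-\delta},\qquad\av{|J_{ij}|^4}\le C_0N^{-2},\qquad\text{and}\qquad\av{|J_{ij}|^2}=N^{-1},\quad\av{J_{ij}^2}=0\quad(i<j).
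\]

We truncate in a standard way (cf.\ \cite{EKYY}). Suppose that an entry $x_{ij}$ has bounded moment of order $p\ge4+\kappa$, and put $L=N^{1/2-2\delta}$. Let $\mathcal E$ be the union of $\{|x_{ij}|>L\}$ and an independent event of probability $L^{-p}$. Then $\Prob(\mathcal E)\le CL^{-p}$, and the second moment of $x_{ij}$ given $\mathcal E$ is at most $CL^2$. On $\mathcal E$, replace $x_{ij}$ by a four-point variable with the same conditional mean and covariance. This variable is bounded by $CL$.

The resulting matrix is admissible, and equals the original with probability $1-O(N^2L^{-p})=1-o(1)$. If all moments are bounded, the error can be made smaller than any prescribed power of $N$. It thus suffices to prove Theorem~\ref{univ} for admissible matrices, and we may treat the Gaussian ensemble as admissible.

Let $\cG=(H-i\eta)^{-1}$, where $H=\left(\begin{smallmatrix}0&J-z\\(J-z)^\dagger&0\end{smallmatrix}\right)$. We regard $H$ and $\cG$ as $N\times N$ arrays of $2\times2$ blocks.

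\begin{lemma}\label{local}
Let $J$ be admissible and $0<\ep<\delta$. With overwhelming probability, uniformly over admissible laws,
\[
\max_{i,j}\|\cG_{ij}\|_\op\le C\max\{1,N^{-1+\ep}/\eta\}\qquad\text{for all }|z|\le2,\ 0<\eta\le1 .
\]
\end{lemma}

\textit{Proof}.---We have $H_{ij}=h_{ij}-\delta_{ij}Z$, with $h_{ij}=\left(\begin{smallmatrix}0&J_{ij}\\\bar J_{ij}&0\end{smallmatrix}\right)$ and $Z=\left(\begin{smallmatrix}0&z\\\bar z&0\end{smallmatrix}\right)$. Since $J=J^T$, each diagonal block has the form $\cG_{jj}=\left(\begin{smallmatrix}i\alpha_j&c_j\\\bar c_j&i\alpha_j\end{smallmatrix}\right)$ with $\alpha_j>0$. It is therefore a positive number $g_j$ times a unitary matrix.

The Ward identity $\cG\cG^\dagger=\operatorname{Im}\cG/\eta$ gives $\|\partial_\eta\cG_{ij}\|_\op\le\sqrt{g_ig_j}/\eta$. So halving $\eta$ changes each $g_j$, and the maximal block norm, by at most a factor of two. This multiplicative continuity argument is taken from Ref.~\cite{BKY}. It reduces the lemma to dyadic $\eta\ge N^{-1+\ep}$. By Lipschitz continuity, we may also restrict $z$ to a net of polynomial size.

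Let $\cG^{(i)}$ be the resolvent with block $i$ removed. For $j\ne i$,
\[
\cG_{ii}^{-1}=h_{ii}-Z-i\eta-\sum_{l,n\ne i}h_{il}\cG^{(i)}_{ln}h_{ni},\qquad\cG_{ij}=-\cG_{ii}\sum_{l\ne i}h_{il}\cG^{(i)}_{lj},\qquad\cG^{(i)}_{ln}=\cG_{ln}-\cG_{li}\cG_{ii}^{-1}\cG_{in}.
\]
Consider a linear or quadratic form in the variables $J_{il},\bar J_{il}$, $l\ne i$, with coefficients independent of them. Let $b_{\max}$ and $b_{\rm rms}$ be the maximum and the root mean square of the moduli of the coefficients. With overwhelming probability, the form is within $N^{\ep/4}(N^{-\delta/2}b_{\max}+b_{\rm rms})$ of its conditional mean. This standard bound follows from decoupling and Rosenthal's inequality; cf.\ \cite{EKYY}.

Let $A=5$ if $|z|\le1/20$, and $A=25$ otherwise. We show, by induction down the dyadic scales, that all block norms are at most $A$ and all $g_j\ge1/A$. At a new scale these bounds hold with $2A$ in place of $A$. Hence $b_{\max}\le C$ in the forms above, and the Ward identity gives $b_{\rm rms}\le C(N\eta)^{-1/2}$. At $\eta=1$ these two estimates hold automatically.

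Put $\alpha=N^{-1}\sum_j\alpha_j$. By interlacing, removing one block changes $\alpha$ by $O(1/(N\eta))$. Using $\av{J_{il}^2}=0$, we obtain
\[
\cG_{jj}^{-1}=-Z-i(\eta+\alpha)+o(1),\qquad\cG_{lj}=o(1)\quad(l\ne j).
\]
Put $\varrho^2=|z|^2+(\eta+\alpha)^2$. Then
\[
g_j^{-1}=\varrho+o(1),\qquad\varrho\ge\frac1{2A}-o(1),\qquad\alpha=\frac{\eta+\alpha}{\varrho^2}+o(1).
\]
It follows that $\varrho\le3+1/\varrho+o(1)$, so $\varrho\le4$ and $g_j\ge1/5$. If $|z|>1/20$, then $\varrho\ge|z|$ gives $g_j\le25$. If $|z|\le1/20$ and $\varrho\le1/2$, the last equation forces $\eta+\alpha=o(1)$. Then $\varrho\le1/20+o(1)$, contradicting $\varrho\ge1/10-o(1)$. So in this case $\varrho>1/2$ and $g_j\le5$. This closes the induction. \hfill$\square$

\subsection{Observables}

From now on $\ep=\delta/2000$ and $\eta_0=N^{-1-\ep}$. Let $\xi$ be an independent standard complex Gaussian, included in all averages. Put
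\begin{align*}
M&=J-r-N^{-3/4}\xi,& M_w&=M-w/\sqrt N,\\
u_\eta(w)&=\log\det(M_w^\dagger M_w+\eta^2),& v_\eta(w)&=u_\eta(w)-u_{\eta_0}(0)-2\lambda\Re w .
\end{align*}
The extra shift moves every $\zeta_i$ by $N^{-1/4}\xi$ and leaves the eigenvectors unchanged, so it does not affect the limit.

Let $X$ be a vector of finitely many statistics of the form $\int\psi(v_\eta(w))\,\nu(dw)$. In each, $\nu$ is a fixed probability measure of compact support, $\eta_0\le\eta\le N^{-1/2}$, and $\psi$ is a fixed smooth real function with bounded derivatives of every positive order. Let $\varphi$ be a smooth function, possibly depending on $N$, such that
\begin{equation}\label{test}
N^{-C}\le\varphi(X)\le N^C(1+\|X\|)^C,\qquad|\partial^\alpha\varphi|\le C_\alpha N^{\ep|\alpha|}\varphi .
\end{equation}
Any fixed smooth function of compact support satisfies (\ref{test}) after adding a constant.

\begin{proposition}\label{two}
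For any two admissible ensembles $J$ and $J'$, $\av{\varphi(X)}_J=(1+O(N^{-\ep}))\av{\varphi(X)}_{J'}$.
\end{proposition}

Write $F(M)=\varphi(X)$. This function and its derivatives are deterministically bounded by powers of $N$. Let $\mathcal M$ be the supremum of $\av F$ over all admissible ensembles of size $N$, and put $\mathcal L=N^{40\ep}\mathcal M$.

Let $\partial_{ab}=\partial_{ba}$ be the holomorphic derivative in the direction $e_{ab}+e_{ba}$, where $e_{ab}$ are the matrix units. Let $\bp_{ab}$ be its conjugate. A \emph{monomial} $D$ is a product of such operators. All degrees $d$ used below are at most $10$.

For $d\ge1$, $Du_\eta$ is a sum of boundedly many products of $d$ entries of $\cG$. On the event of Lemma~\ref{local}, with $|\xi|\le\log N$, these entries are $O(N^{2\ep})$. Hence $|DF|\le CN^{3\ep d}F$ there. If one entry $J_{ij}=J_{ji}$ changes by $O(N^{-\delta})$, the resolvent identity preserves the bound $O(N^{2\ep})$, and $F$ changes by a factor $1+o(1)$. The complementary event is negligible by (\ref{test}). Thus
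\begin{equation}\label{apriori}
\av{(1+|\xi|)\sup|DF|}\le\mathcal L,
\end{equation}
where the supremum is over all values $|J_{ij}|\le N^{-\delta}$ of any one prescribed entry.

This supremum is independent of $J_{ij}$. Therefore a Taylor remainder of order $n$ in that entry has mean $O(\av{|J_{ij}|^n}\mathcal L)$. In particular, setting $J_{ij}$ to zero changes $\av{DF}$ by $O(\mathcal L/N)$.

\subsection{Loop equations}

Put $\ell(D)=\av{DF}/\mathcal L$, so that $|\ell(D)|\le1$. The following improvement is the central step.

\begin{lemma}\label{loop}
For every admissible ensemble and every monomial of degree $1\le d\le6$, $|\ell(D)|\le CN^{-\delta/32}$.
\end{lemma}

\textit{Proof}.---Write $\approx$ for equality up to $O(N^{-\delta})$. The symbol $\bullet$ denotes an index averaged over $1,\dots,N$. Omitting finitely many of its values costs only $O(1/N)$.

The operator $\sum_j\partial_{jj}$ acts on functions of $M$ as $-2N^{3/4}\partial_\xi$. Gaussian integration by parts in $\xi$ and (\ref{apriori}) give
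\begin{equation}\label{shift}
\ell(\partial_{\bullet\bullet}D)\approx0,\qquad\ell(\bp_{\bullet\bullet}D)\approx0 .
\end{equation}

Next consider the generators of congruences, $V_{ab}=\sum_jM_{aj}\partial_{bj}$. The operator $V_{ab}$ differentiates holomorphically in the direction $e_{ba}M+Me_{ab}$. Direct differentiation gives
\[
V_{ab}u_\eta(w)=2\delta_{ab}-\eta^2\big[(M_wM_w^\dagger+\eta^2)^{-1}\big]_{ab}-\eta^2\big[(M_w^\dagger M_w+\eta^2)^{-1}\big]_{ba}+\frac w{\sqrt N}\,\partial_{ab}u_\eta(w).
\]
The constant cancels in $v_\eta$. Every other term consists of entries of $\cG$ multiplied by $O(N^{-1/2})$. Hence $\av{DV_{ab}F}=O(N^{-1/2}\mathcal L)$.

Now write $DV_{ab}=[D,V_{ab}]+\sum_jM_{aj}\partial_{bj}D$. In the term $j=a$, use $M_{aa}=-r+O(N^{-\delta}(1+|\xi|))$. For $j\ne a$, Taylor expansion in $J_{aj}$ gives
\[
\av{J_{aj}\partial_{bj}DF}=N^{-1}\av{\bp_{aj}\partial_{bj}DF}+O(N^{-3/2}\mathcal L).
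\]
We obtain, for all $a,b,D$, the loop equation
\begin{equation}\label{LE}
\ell([D,V_{ab}])\approx r\,\ell(\partial_{ab}D)-\ell(\bp_{a\bullet}\partial_{b\bullet}D).
\end{equation}
Since $F$ is real, the conjugate equation also holds. Combining the two gives
\begin{align}
\ell([D,V_{ab}+\bar V_{ab}])&\approx\ell([D,V_{ba}+\bar V_{ba}]),\label{rot}\\
\ell([D,V_{ab}-\bar V_{ba}])&\approx r\,\ell\big((\partial_{ab}-\bp_{ab})D\big).\label{uni}
\end{align}
The commutators follow from $[\partial_{ce},V_{ab}]=\delta_{ac}\partial_{be}+\delta_{ae}\partial_{bc}$. Thus $[D,V_{ab}+\bar V_{ab}]$ is the sum over all ways of replacing one occurrence of the index $a$ in $D$ by $b$.

Let $\omega_d=N^{-\delta}+\max_{1\le\deg D\le d}|\ell(D)|$, and let $D$ have degree $d$. Choose an occurrence of some index $a$ in $D$, replace it by an index $b$ absent from $D$, and apply (\ref{rot}) to the result. The right side is $\ell(D)$. The left side is a sum of at most $2d-1$ terms, each of degree $d$ and containing $b$ exactly twice.

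Average over $b$. Up to conjugation and renaming of indices, each term then has one of three forms, in which $D'$ does not contain $\bullet$.

(i) $\ell(\partial_{\bullet\bullet}D')$. This is $O(N^{-\delta})$ by (\ref{shift}). It is the only possibility when $d=1$, so $\omega_1\le CN^{-\delta}$.

(ii) $\ell(\bp_{a\bullet}\partial_{b\bullet}D')$. This is $O(\omega_{d-1})$ by (\ref{LE}). No term of degree zero occurs, since $[1,V_{ab}]=0$.

(iii) $\ell_*=\ell(\partial_{a\bullet}\partial_{b\bullet}D')$. Let $c$ be a new index. Apply (\ref{uni}) with indices $a,c$ to $\partial_{bc}D'$, and average over $c$. Together with (ii), this gives $r|\ell_*|\le C\omega_{d-1}$. Next apply (\ref{uni}) with indices $c,c$ to $\partial_{ac}\partial_{bc}D'$. The commutator is twice this monomial, so $|\ell_*|\le C(r+N^{-\delta})$. The two bounds imply $|\ell_*|^2\le C\omega_{d-1}$.

Hence $\omega_d\le C\sqrt{\omega_{d-1}}$ for $2\le d\le6$, and the lemma follows. \hfill$\square$

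\subsection{Replacement of the entries}

Put $\omega=N^{-\delta/32}$. Third derivatives gain an extra factor from parity, in the spirit of the unmatched-index argument of Ref.~\cite{SX}. Let $D=\partial_{ij}^p\bp_{ij}^{3-p}$ with $i\ne j$. Changing the signs of the off-diagonal entries in row and column $i$ preserves $F$ and reverses the sign of $DF$.

Make these $N-1$ sign changes one at a time. Each intermediate ensemble is admissible, and each change preserves the first two moments. By Taylor expansion and Lemma~\ref{loop} in degree six, it alters $\ell(D)$ by $O(N^{-3/2}\omega+N^{-2})$. Summing gives
\begin{equation}\label{third}
|\ell(D)|\le CN^{-1/2}\omega .
\end{equation}

Now pass from $J$ to $J'$ one entry at a time, again through admissible ensembles. For an off-diagonal entry, the terms of order at most two cancel. By (\ref{third}) and Lemma~\ref{loop}, the terms of orders three and four are $O(N^{-2}\omega\mathcal L)$. The remainder is $O(N^{-2-\delta}\mathcal L)$. For a diagonal entry, the second-order term is $O(N^{-1}\omega\mathcal L)$ and the remainder is $O(N^{-3/2}\mathcal L)$. In total,
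\[
|\av F_J-\av F_{J'}|\le CN^{40\ep-\delta/32}\mathcal M\le N^{-\ep}\mathcal M .
\]
By the definition of $\mathcal M$, every admissible average lies in $[(1-N^{-\ep})\mathcal M,\mathcal M]$. This proves Proposition~\ref{two}.

\section{From determinants to eigenvalues and overlaps}\label{S4}

\subsection{Convergence in law}

Put $\eta_*=(Nm)^{-1/2}$, so that $N^{-1}\le\eta_*\le CN^{-3/4}$. Define
\[
f_N(w)=e^{-\lambda w}\frac{\det M_w}{\det M},\qquad h(w)=\eta_*^2\|M_w^{-1}\|^2,\qquad \mathcal A_N=|f_N|^2h,\qquad\Delta_\eta=u_\eta-u_0 .
\]
Because of $\xi$, $\det M\ne0$ almost surely. The function $f_N$ is entire with $f_N(0)=1$, and $\mathcal A_N$ is the squared norm of an entire matrix function. The zeros of $f_N$ are the shifted points $\zeta_i$. The spectral projector of a simple eigenvalue has squared norm $\mathcal O_{ii}$. Hence the mark at a simple zero $\zeta$ is
\begin{equation}\label{mark}
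\sigma=\lim_{w\to\zeta}|w-\zeta|^2h(w)=\mathcal A_N(\zeta)/|f_N'(\zeta)|^2 .
\end{equation}
In terms of the singular values $s_i$ of $M_w$, we have $\Delta_\eta=\sum_i\log(1+\eta^2/s_i^2)$. Therefore, for $t>0$,
\begin{equation}\label{Delta}
\log(1+t^2h)\le\Delta_{t\eta_*}\le t^2h,\qquad v_\eta(w)=\log|f_N(w)|^2+\Delta_\eta(w)-\Delta_{\eta_0}(0).
\end{equation}

\textit{Removing the regularization}.---Let
\[
\mathcal Y(w)=v_{2\eta_0}(w)-v_{\eta_0}(w)=\sum_i\log\Big(1+\frac{3\eta_0^2}{s_i^2+\eta_0^2}\Big).
\]
If $\mathcal Y(w)\le1/2$, then all $s_i>\eta_0$. Comparing term by term gives
\begin{equation}\label{good}
\mathcal Y(w)\le\tfrac12\quad\Longrightarrow\quad\Delta_{\eta_0}(w)\le\mathcal Y(w).
\end{equation}
In the Gaussian ensemble, $\mathcal Y(w)\le4N^{-2\ep}h(w)\to0$ in probability by Lemma~\ref{one}. By Proposition~\ref{two}, $\mathcal Y(w)\to0$ in probability in every admissible ensemble. Hence $\Delta_{\eta_0}(w)\to0$ in probability for each fixed $w$.

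\textit{Tightness}.---Consider first the Gaussian ensemble. Lemma~\ref{one} makes the supremum of $|f_N|$ on each disk tight. The same holds for $\mathcal A_N$, because $\mathcal A_N^{1/4}$ is subharmonic and $\langle h(w)^{1/4};\,|\xi|\le\log N\rangle\le C$ on each disk.

In a compact family of entire functions equal to $1$ at the origin, every member is bounded below, by a common positive constant, on some circle of radius in $[K,K+1]$. On that circle use $v_{\eta_*}\le\log|f_N|^2+\mathcal A_N/|f_N|^2$. By the Cauchy--Binet formula, $e^{u_\eta}$ is a sum of squared moduli of polynomials in $w$, so $v_\eta$ is subharmonic. The maximum principle now shows that $\sup_{|w|\le K}(v_{\eta_*})_+$ is tight.

It follows that the average of $\log(1+e^{v_{\eta_*}})$ over any disk is tight. Proposition~\ref{two} transfers this to every admissible ensemble. There the submean inequality again makes $\sup_{|w|\le K}(v_{\eta_*})_+$ tight. By (\ref{Delta}),
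\[
|f_N|^2+\mathcal A_N\le\exp[v_{\eta_*}+\Delta_{\eta_0}(0)].
\]
Cauchy's estimates then make the pair $(f_N,\mathcal A_N)$ tight for locally uniform convergence.

\textit{Identification of the limit}.---Take any subsequence along which the pair converges in law, both for $J$ and for the Gaussian ensemble. Call the limits $(f,\mathcal A)$ and $(\tilde f,\tilde{\mathcal A})$. By Fubini's theorem, for almost every $w$ both $f(w)$ and $\tilde f(w)$ are almost surely nonzero. At such points $h(w)$ is tight.

At finitely many such points, apply Proposition~\ref{two} to $v_{\eta_0}$ and $v_{t\eta_*}$, with $t$ fixed. By (\ref{Delta}), up to errors that vanish in probability,
\[
v_{\eta_0}=\log|f_N|^2,\qquad t^{-2}(v_{t\eta_*}-v_{\eta_0})=h+O(t^2h^2).
\]
Let $N\to\infty$ and then $t\to0$. The pairs $(|f|,\mathcal A)$ and $(|\tilde f|,\tilde{\mathcal A})$ have the same finite-dimensional laws on a dense set of points. By continuity, they have the same law.

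The zeros of $\tilde f$ are simple by Sec.~\ref{S2}, and hence so are those of $f$. By Hurwitz's theorem and (\ref{mark}), the marked zeros converge to a configuration determined by $(|f|,\mathcal A)$. Its law is therefore the Gaussian limit. Since the subsequence was arbitrary, Theorem~\ref{univ}(a) follows.

\subsection{Convergence of correlation functions}

Let $\mathcal N$ be the number of zeros of $f_N$ in $|w|\le K$. Part (b) follows from (a) by uniform integrability, once we show that $\av{\mathcal N^p}\le C$ for every $p,K$ and every admissible ensemble.

Choose $k>p/\ep$ and put $w_j=j/k$ for $j\le k$. The function
\[
\varphi=\prod_{j=1}^k\Big(N^{-\ep}+\frac{\mathcal Y(w_j)^2}{1+\mathcal Y(w_j)^2}\Big)
\]
satisfies (\ref{test}). In the Gaussian ensemble, $\mathcal Y(w_j)\le4N^{-\ep}$ unless $\|(\sqrt NM_{w_j})^{-1}\|^2>N^{1+\ep}$. Applying Lemma~\ref{many} to every subset of the points gives $\av\varphi\le CN^{-\ep k}$. By Proposition~\ref{two}, every admissible ensemble satisfies
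\begin{equation}\label{allbad}
\Prob\big(\mathcal Y(w_j)>\tfrac12\text{ for all }j\big)\le CN^{-\ep k}.
\end{equation}

Let $X_j\ge0$ be the average of $v_{\eta_0}$ over the circle $|w-w_j|=2(K+1)$, minus $v_{\eta_0}(w_j)$. If $\mathcal Y(w_j)\le1/2$, then Jensen's formula, (\ref{good}) and $u_0\le u_{\eta_0}$ give $2\mathcal N\log2\le X_j+1/2$. Since always $\mathcal N\le N$, (\ref{allbad}) yields
\[
\av{\mathcal N^p}\le C\sum_j\av{(1+X_j^2)^p}+CN^{p-\ep k}.
\]
The functions $(1+X_j^2)^p$ satisfy (\ref{test}). It therefore suffices to bound their Gaussian averages.

By (\ref{Delta}), $X_j$ is at most the corresponding quantity for $u_0$, plus the circle average of $\Delta_{\eta_0}$. The first has a uniform exponential tail, by Lemma~\ref{one} centered at the point corresponding to $w_j$. For the second, take $\eta=N^{-1+\ep'}$ with $\ep'>0$ arbitrarily small. The inequality $\log(1+t)\le[1+\log(1+t)]\,t/(1+t)$ and Lemma~\ref{local} give, with overwhelming probability,
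\[
\Delta_{\eta_0}\le[1+\log(1+h)]\sum_i\frac{\eta^2}{s_i^2+\eta^2}\le CN^{\ep'}[1+\log(1+h)].
\]
Moreover, $\Delta_{\eta_0}\le1$ unless $h>N^{2\ep}$. On $|\xi|\le\log N$, Lemma~\ref{one} gives $\Prob(h>L)\le C/L$. On these events the $2p$th moment of $\Delta_{\eta_0}(w)$ is thus at most $1+CN^{2p\ep'-2\ep}(\log N)^{2p}$, which is bounded for small $\ep'$. The exceptional events are negligible, because $X_j\le N^C$ deterministically. Hence $\av{\mathcal N^p}\le C$, and Theorem~\ref{univ}(b) is proved.

\end{document}
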